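\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\T{\mathcal{T}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\CC{\mathcal{C}}
\newcommand\Prob{\mathrm{Prob}}
\newcommand\Sym{\mathrm{Sym}}

\title{Entropy realization by quotients of virtually special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we determine the asymptotic entropies of all the projections of a random walk to the quotients of a finitely generated virtually free group. Under a first moment assumption, they fill the whole interval between zero and the entropy of the walk itself. This proves a conjecture of Ron-George and Yadin. We then obtain the same conclusion for every finitely generated virtually special group. As a consequence, for generating measures with finite first moment, we solve the Furstenberg entropy realization problem for surface groups, closed hyperbolic $3$-manifold groups, right-angled Artin groups and Coxeter groups.
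\end{abstract}

\maketitle

\section{Introduction}

Given a finitely generated group $\Gamma$ and a probability measure $\mu$ on $\Gamma$ with finite Shannon entropy $H(\mu)$, the \textbf{asymptotic entropy} of $(\Gamma,\mu)$ is the number
\[h(\Gamma,\mu)=\lim_{k\to\infty}\frac1k H(\mu^{*k}).\]
This invariant goes back to \cite{avez}. When the support of $\mu$ generates $\Gamma$ as a semigroup, it vanishes exactly when the Poisson boundary is trivial, and it is the largest possible \textbf{Furstenberg entropy}
\[\sum_{g\in\Gamma}\mu(g)\int_X-\log\frac{dg^{-1}\nu}{d\nu}\,d\nu\]
of a $\mu$-stationary space $(X,\nu)$ (see \cite{kv}).

We are interested in the way this invariant varies among the quotients of $\Gamma$. For a normal subgroup $N$, we write $h(\Gamma/N,\mu)$ for the asymptotic entropy of the image of $\mu$ in $\Gamma/N$. The \textbf{normal spectrum} of $(\Gamma,\mu)$ is
\[\mathcal{N}(\Gamma,\mu)=\{h(\Gamma/N,\mu)\mid N\trianglelefteq\Gamma\}\subseteq[0,h(\Gamma,\mu)].\]
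Three larger subsets of this interval have been studied. They consist of the Furstenberg entropies of the ergodic stationary spaces, of the quotients of the Poisson boundary (the \textbf{boundary spectrum}), and of the Poisson bundles over ergodic invariant random subgroups (the \textbf{IRS spectrum}). Describing the first one is the \textbf{Furstenberg entropy realization problem}, which originates in \cite{nz}. A spectrum is called \textbf{full} if it equals $[0,h(\Gamma,\mu)]$.

The author of \cite{bowen} proved that the simple random walk on a free group has full IRS spectrum. This was extended to finitely supported measures in \cite{hy}. The continuity argument of \cite{bowen} was adapted to measures with finite entropy and finite logarithmic moment in \cite[Section 9]{bz}; see also \cite{bo} on the continuity of the entropy of Poisson bundles. For virtually free groups, the authors of \cite{ht} produced ergodic stationary spaces of arbitrarily small positive entropy. The authors of \cite{rgy} then proved that the IRS spectrum is full for symmetric measures with finite second moment.

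In these constructions, a real parameter is available in the law of a random subgroup. Normal subgroups form a totally disconnected space, and much less is known about them. The authors of \cite{tz} asked for a description of the normal spectrum. They proved that for a free group it has no isolated point, with the possible exception of its maximum. The author of \cite{dodds} showed that non-elementary hyperbolic groups have infinite boundary spectrum. In \cite[Conjecture 1.3]{rgy}, Ron-George and Yadin conjectured that every finitely supported symmetric measure on a finitely generated virtually free group has full normal spectrum. They pointed out that it was open whether the normal spectrum of a free group contains any interval.

Let us call $\mu$ \textbf{admissible} if the semigroup generated by its support is a finitely generated subgroup $\Gamma_\mu$, and $\mu$ has finite first moment for a word metric on $\Gamma_\mu$. We call it \textbf{generating} if $\Gamma_\mu=\Gamma$. Finitely supported symmetric measures are admissible, so our first result proves the conjecture.

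\begin{theorem}\label{vfree}
Let $\Gamma$ be a finitely generated virtually free group and let $\mu$ be an admissible probability measure on $\Gamma$. Then $\mathcal{N}(\Gamma,\mu)=[0,h(\Gamma,\mu)]$.
\end{theorem}

For instance, every number in $[0,\frac12\log3]$ is the entropy of the simple random walk on some quotient of the free group of rank two.

Our second result goes beyond virtually free groups. We call a group \textbf{virtually special} if one of its finite index subgroups embeds in a finitely generated right-angled Artin group. Examples include surface groups, finitely generated Coxeter groups \cite{hw}, fundamental groups of closed hyperbolic $3$-manifolds and, more generally, all cubulated hyperbolic groups \cite{agol}. A subgroup is \textbf{separable} if it is an intersection of finite index subgroups.

\begin{theorem}\label{special}
Let $\Gamma$ be a finitely generated group. Assume that
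\begin{enumerate}
\item either $\Gamma$ is virtually special;
\item or $\Gamma$ has a minimal action of general type on a tree, such that the edge stabilizers are separable and some segment has finite pointwise stabilizer.
\end{enumerate}
Then $\mathcal{N}(\Gamma,\mu)=[0,h(\Gamma,\mu)]$ for every generating admissible measure $\mu$. In particular, the boundary spectrum and the IRS spectrum are full, and every number in $[0,h(\Gamma,\mu)]$ is the Furstenberg entropy of an ergodic stationary space.
\end{theorem}

To our knowledge, even the last assertion is new for closed surface groups. The conclusion cannot hold for all hyperbolic groups, because property (T) forces a gap above zero \cite{nevo}. We do not know whether the first moment assumption can be weakened to finite entropy. The array below compares our results with the earlier ones.

\begin{center}\small
\begin{tabular}{c|c|c}
 & Virtually free groups & Virtually special groups\\ \hline
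IRS spectrum & full \cite{bowen,hy,rgy} & full (Theorem \ref{special})\\ \hline
Normal spectrum & free case: no isolated point & \\
 & below the maximum \cite{tz}; & \\
 & full (Theorem \ref{vfree}) & full (Theorem \ref{special})
\end{tabular}
\end{center}

Our method has a parallel in \cite{bontemps}, where subgroup mixing in Baumslag-Solitar groups is proved in two steps. First, the random walk leaves a finite core for good. Second, preactions can be pasted together away from this core. Here we paste preactions so as to obtain quotients of very slow growth, and the escape of the walk shows that these quotients together remember the whole Poisson boundary. We borrow from several works. Gluing Schreier graphs and using transience to estimate entropy appear in \cite{bowen,hy}. The stabilization of a label over a transient walk with trivial boundary is the lamplighter mechanism of \cite{kv}. Increasing entropy slightly by a diagonal product is the idea of \cite{tz}. The groups of slow growth that we start from are those of \cite{gh}.

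Section \ref{prelim} collects what we need about entropy, boundaries and trees. Section \ref{proofs} contains the pasting construction and the proof of Theorem \ref{vfree}, followed by the proof of Theorem \ref{special}.

\tableofcontents

\section{Preliminaries and notations}\label{prelim}

Graphs are understood as in \cite{serre}: edges are oriented, and $\overline e$ is the reverse of $e$. Actions on trees are without inversion. A segment is a finite geodesic with at least one edge. The letter $\Gamma$ denotes a group with a fixed finite generating set, and $|g|$ is the word length. Quotients of $\Gamma$ are endowed with the images of this generating set and of $\mu$. Such an image of $\mu$ is admissible (\textit{resp.} generating) whenever $\mu$ is. We write $G_k=S_1\cdots S_k$ for the random walk, where the $S_i$ are independent with law $\mu$. We abbreviate $h(\Gamma/N,\mu)$ to $h(\Gamma/N)$.

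\subsection{Entropy and growth of quotients}

Let $\mu$ be admissible. The \textbf{growth rate} of $\Gamma/N$ is
\[\omega(\Gamma/N)=\lim_{r\to\infty}\frac1r\log\big|\{Ng : |g|\le r\}\big|,\]
and this limit is an infimum. The measure $\mu$ has finite entropy, and Guivarc'h's inequality \cite{guivarch} gives
\begin{equation}\label{fund}
h(\Gamma/N)\le\omega(\Gamma/N)\,\mathbb{E}|S_1|.
\end{equation}

\begin{lemma}\label{submod}
Let $N_i\subseteq M_i$ be normal subgroups of $\Gamma$, for $1\le i\le r$. Then
\[0\le h\Big(\Gamma/\bigcap_iN_i\Big)-h\Big(\Gamma/\bigcap_iM_i\Big)\le\sum_i\big(h(\Gamma/N_i)-h(\Gamma/M_i)\big).\]
In particular, $h(\Gamma/(M\cap N))\le h(\Gamma/M)+h(\Gamma/N)$ for all normal subgroups $M,N$.
\end{lemma}

\begin{proof}
The coset of $G_k$ modulo $\bigcap_iN_i$ carries the same information as the tuple $(N_iG_k)_i$, and $M_iG_k$ is a function of $N_iG_k$. Hence
\[H\big((N_iG_k)_i\big)-H\big((M_iG_k)_i\big)=H\big((N_iG_k)_i\mid(M_iG_k)_i\big)\le\sum_iH(N_iG_k\mid M_iG_k).\]
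The $i$-th term equals $H(N_iG_k)-H(M_iG_k)$. Divide by $k$ and let $k\to\infty$. For the last assertion, use the pairs $M\subseteq\Gamma$ and $N\subseteq\Gamma$.
\end{proof}

Let $\Gamma_0\le\Gamma$ have finite index. The \textbf{hitting measure} $\mu_0$ is the law of $G_\tau$, where $\tau=\min\{k\ge1\mid G_k\in\Gamma_0\}$. Its support generates $\Gamma_\mu\cap\Gamma_0$ as a semigroup. It has finite first moment by Wald's identity, so it is admissible. For every normal subgroup $K$ of $\Gamma$ contained in $\Gamma_0$, the Abramov formula of \cite{hlt}, applied to the image of $\Gamma_\mu$ in $\Gamma/K$, reads
\begin{equation}\label{abramov}
h(\Gamma_0/K,\mu_0)=[\Gamma_\mu:\Gamma_\mu\cap\Gamma_0]\;h(\Gamma/K,\mu).
\end{equation}

\subsection{Poisson boundaries of quotients}\label{poisson}

In this subsection $\mu$ is admissible and generating. We refer to \cite{kv,kaim} for the following facts. Let $(B,\B,\nu)$ be the Poisson boundary and let $\xi\in B$ be the boundary point of the walk. All $\sigma$-algebras are taken modulo null sets. For $\A\subseteq\B$, we call a random variable \textbf{$\A$-measurable} if it is almost surely an $\A$-measurable function of $\xi$.

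A function $u$ on $\Gamma$ is \textbf{harmonic} if $u(x)=\sum_g\mu(g)u(xg)$ for all $x$. The formula $u(x)=\int\varphi\,d(x\nu)$ defines an equivariant isometry from $L^\infty(B,\nu)$ onto the space of bounded harmonic functions. We call $\varphi$ the \textbf{boundary value} of $u$. Almost surely, $u(G_k)\to\varphi(\xi)$.

For $N\trianglelefteq\Gamma$, let $\B^N$ be the $\sigma$-algebra of $N$-invariant sets. It is $\Gamma$-invariant, and it defines the Poisson boundary of $\Gamma/N$. In particular, if $\theta$ is a map from $\Gamma/N$ to a compact metric space and $\theta(NG_k)$ converges almost surely, then the limit is $\B^N$-measurable. Moreover,
\begin{equation}\label{info}
h(\Gamma/N)=H(S_1)-H(S_1\mid\B^N),
\end{equation}
and $\B^N$ is trivial if and only if $h(\Gamma/N)=0$.

\begin{lemma}\label{closed}
Let $\mathcal{M}$ be a family of normal subgroups of $\Gamma$, and let $\A$ be the $\sigma$-algebra generated by the $\B^M$ for $M\in\mathcal{M}$.
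\begin{enumerate}
\item Let $(u_l)$ be a uniformly bounded sequence of harmonic functions, each invariant under some $M\in\mathcal{M}$. If $u_l\to u$ pointwise, then $u$ is harmonic and its boundary value is $\A$-measurable.
\item If $\A=\B$, then for every $\varepsilon>0$ there are $M_1,\ldots,M_r\in\mathcal{M}$ such that $h(\Gamma/\bigcap_iM_i)\ge h(\Gamma)-\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The boundary values of the $u_l$ form a bounded sequence in the weak-$*$ closed subspace $L^\infty(B,\A,\nu)$. Let $\varphi$ be a weak-$*$ cluster point. Since $x\nu\ll\nu$, we have $\int\varphi\,d(x\nu)=u(x)$ for all $x$.

(2) As $L^2(B,\nu)$ is separable, $\B$ is generated by a sequence $(\B^{M_i})_{i\ge1}$ with $M_i\in\mathcal{M}$. The $\sigma$-algebras $\B^{M_1\cap\cdots\cap M_r}$ then increase to $\B$. Since $H(S_1)<\infty$, we conclude by \eqref{info} and martingale convergence.
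\end{proof}

We will also use Varopoulos' theorem \cite[Theorem 3.24]{woess}: the walk is transient unless $\Gamma$ is virtually $\mathbb{Z}^d$ with $d\le2$.

\subsection{Actions on trees}\label{trees}

An action on a tree is \textbf{minimal} if there is no proper invariant subtree. It is of \textbf{general type} if there are two hyperbolic elements with no common fixed end. An action that is not of general type fixes a vertex, fixes an end or preserves a line. An action of general type has a unique minimal invariant subtree, and every segment of this subtree lies on the axis of a hyperbolic element \cite[Lemma 4.3]{paulin}.

\begin{theorem}\label{boundary}
Let $\Gamma\curvearrowright\T$ be a minimal action of general type on a tree, in which some segment has finite pointwise stabilizer. Let $\mu$ be admissible and generating, and let $v$ be a vertex. Then $G_k\cdot v$ converges almost surely to an end, and $\partial\T$, endowed with the law of this end, is the Poisson boundary of $(\Gamma,\mu)$.
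\end{theorem}

Indeed, the convergence is proved in \cite{mt}. A hyperbolic element whose axis contains the given segment is WPD by \cite[Corollary 4.3]{mo}. By \cite[Theorem 1.2]{cfft}, the Gromov boundary is the Poisson boundary for every non-elementary action on a geodesic hyperbolic space with a WPD element and every generating measure of finite entropy. For a free group acting on its Cayley tree, the result is already in \cite{kaim}.

\subsection{Non-amenable groups of slow growth}

Let $\CC$ be the class of finitely generated groups having a finite index subgroup that embeds in a direct product of finitely many free groups. It is stable under finite direct products, finitely generated subgroups and finite index overgroups. The next lemma comes from \cite{gh}, and we recall its proof.

\begin{lemma}\label{slow}
For every $\varepsilon>0$, there is a non-amenable group $\Delta\in\CC$ with four generators, with respect to which $\omega(\Delta)\le\varepsilon$.
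\end{lemma}

\begin{proof}
Let $D=\{1,a\}*\{1,b,c,d\}$ be the free product of $\mathbb{Z}/2\mathbb{Z}$ and the Klein four-group. It is virtually free and non-amenable. Define a morphism $\psi:D\to D^2\rtimes\Sym(2)$ by sending $a$ to the transposition and
\[b\mapsto(a,c),\qquad c\mapsto(a,d),\qquad d\mapsto(1,b).\]
Iterating $\psi$ in each coordinate gives morphisms $\psi_n:D\to D^{2^n}\rtimes\Sym(2^n)$. Their permutation parts define an action on the rooted binary tree. The image of this action is the first Grigorchuk group $\mathfrak{G}$, which satisfies $\omega(\mathfrak{G})=0$ \cite{grig}.

The group $\Delta_n=\psi_n(D)$ belongs to $\CC$. The elements $b,c,d,aba$ fix the first level, and their second coordinates are $c,d,b,a$. By induction, the stabilizer in $\Delta_n$ of the last vertex of level $n$ maps onto $D$ through the last coordinate. So $\Delta_n$ is non-amenable.

The coordinates of $\psi(g)$ have length at most $(|g|+1)/2$. Thus those of $\psi_n(g)$ lie in $\{1,a,b,c,d\}$ for large $n$. As $a,b,c,d$ are non-trivial in $\mathfrak{G}$, an element that is trivial in $\mathfrak{G}$ is trivial in $\Delta_n$ for large $n$. Choose $r\ge1$ such that the $r$-ball of $\mathfrak{G}$ has at most $e^{\varepsilon r}$ elements. The same then holds in $\Delta_n$ for large $n$, whence $\omega(\Delta_n)\le\varepsilon$.
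\end{proof}

\section{Random walks on trees and on pasted Schreier graphs}\label{proofs}

Both theorems will follow from the possibility of breaking the entropy into small pieces.

\begin{definition}
Let $\mu$ be admissible. The pair $(\Gamma,\mu)$ is \textbf{divisible} if, for every $\varepsilon>0$, there are normal subgroups $M_1,\ldots,M_r$ of $\Gamma$ such that
\begin{itemize}
\item $\Gamma/M_i\in\CC$ and $\omega(\Gamma/M_i)\le\varepsilon$ for every $i$;
\item $h(\Gamma/\bigcap_iM_i)\ge h(\Gamma)-\varepsilon$.
\end{itemize}
\end{definition}

Changing the generating set multiplies growth rates by a bounded factor, so it does not affect this property. A pair of zero entropy is divisible, with $M_1=\Gamma$.

\subsection{Proof of Theorem \ref{vfree}}

The argument has three steps.

\smallskip\noindent\textbf{1st step: Escaping} (Subsection \ref{escaping}). The walk eventually stops crossing the images of a finite set of edges, simultaneously in a whole tower of quotients of the tree.

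\smallskip\noindent\textbf{2nd step: Pasting} (Subsection \ref{pasting}). We cut four edges in the Cayley graph of a finite quotient of a free group, and we paste copies of the result according to the group of Lemma \ref{slow}. The quotient obtained in this way has slow growth, however large the finite graph is. By the first step, these quotients together detect the end to which the walk converges. Hence free groups are divisible.

\smallskip\noindent\textbf{3rd step: Iterating} (Subsection \ref{reaching}). The small pieces are divisible in their turn. We add pieces until a prescribed value is exceeded, then divide the last one and start again.

\subsubsection{Escaping a finite core}\label{escaping}

Let $\Gamma$ act on a tree with base vertex $v$, and let $\mu$ be admissible and generating. The \textbf{trace} of the walk is the edge path obtained by concatenating the geodesics $[G_k\cdot v,G_{k+1}\cdot v]$ for $k\ge0$.

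\begin{lemma}\label{escape}
Let $E$ be a finite set of edges, and let $P_1\supseteq P_2\supseteq\cdots$ be normal subgroups of $\Gamma$. Assume that
\begin{itemize}
\item the walk on $\Gamma/P_1$ is transient;
\item for every $e\in E$, the orbit $P_1e$ has finite stabilizer in $\Gamma/P_1$;
\item for every $e\in E$, one has $\bigcap_jP_je=\{e\}$.
\end{itemize}
Then, almost surely, the trace crosses edges of $P_1E$ only finitely many times. Moreover, almost surely, for all large $j$ and all $e\in E$, it crosses no edge of $P_je\smallsetminus\{e\}$.
\end{lemma}

\begin{proof}
Let $R=\sum_{k\ge0}\mathbb{P}(G_k\in P_1)$, which is finite. By the strong Markov property, the expected number of visits to any coset of $P_1$ is at most $R$. Fix $e\in E$, and let $s$ be the order of the stabilizer of $P_1e$ in $\Gamma/P_1$. For any edge $f$, the set $\{x\in\Gamma\mid xf\in P_1e\}$ is a union of at most $s$ cosets of $P_1$. Since $S_{k+1}$ is independent of $G_k$, the expected number of crossings of $P_1e$ is
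\[\sum_{g\in\Gamma}\mu(g)\sum_{f\in[v,g\cdot v]}\ \sum_{k\ge0}\mathbb{P}(G_kf\in P_1e)\le sR\;\mathbb{E}\,d(v,S_1\cdot v)<\infty.\]
This proves the first assertion. Each of the finitely many crossed edges of $P_1e\smallsetminus\{e\}$ lies outside $P_je$ for large $j$, which proves the second.
\end{proof}

\subsubsection{Pasting preactions along a group of slow growth}\label{pasting}

In this subsection, $F$ is a free group of finite rank at least $2$, with a fixed basis and Cayley tree $\T$ based at $1$. The measure $\mu$ is admissible and generating, and we identify $B$ with $\partial\T$ by Theorem \ref{boundary}.

Fix $\varepsilon>0$. Let $\mathcal{M}$ be the set of $M\trianglelefteq F$ such that $F/M\in\CC$ and $\omega(F/M)\le\varepsilon$. Let $\A$ be the $\sigma$-algebra generated by the $\B^M$ for $M\in\mathcal{M}$. It is $F$-invariant, and our goal is to show that $\A=\B$. By Lemma \ref{slow}, we can fix a non-amenable group $\Delta=\langle\delta_1,\ldots,\delta_4\rangle$ in $\CC$ with $\omega(\Delta)\le\varepsilon/4$.

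For a non-empty reduced word $w$, let $[w]\subseteq\partial\T$ be the set of ends that begin with $w$. Fix non-empty reduced words $w_1,\ldots,w_4$, none of which is a prefix of another. Let $e_i$ be the last edge of the geodesic from $1$ to $w_i$, and let $E=\{e_i,\overline{e}_i\mid1\le i\le4\}$. We call $N\trianglelefteq F$ \textbf{separating} if the eight edges of $E$ lie in distinct $N$-orbits.

Given such an $N$, label the edges of $Ne_i$ by $\delta_i$, those of $N\overline{e}_i$ by $\delta_i^{-1}$, and all other edges by $1$. For $x,y\in F$, let $\kappa_N(x,y)\in\Delta$ be the product of the labels along an edge path from $x$ to $y$. It does not depend on the path, since $\T$ is a tree. We have
\[\kappa_N(x,z)=\kappa_N(x,y)\kappa_N(y,z),\qquad\kappa_N(nx,ny)=\kappa_N(x,y)\quad(n\in N).\]
Therefore $F$ acts on the right on $\Delta\times(F/N)$ by
\[(\delta,Nx)\cdot g=\big(\delta\,\kappa_N(x,xg),\,Nxg\big).\]
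We denote by $M(N)$ the kernel of this action.

Here is a description of its Schreier graph. Deleting the images of the $e_i$ from the Cayley graph of $F/N$ leaves a \textbf{preaction}, that is, a partial bijection for each element of the basis. We take one copy of this preaction for each $\delta\in\Delta$. We then paste the source of $e_i$ in the copy $\delta$ to its target in the copy $\delta\delta_i$.

\begin{lemma}\label{small}
If $N$ is separating and has finite index, then $M(N)\in\mathcal{M}$.
\end{lemma}

\begin{proof}
Let $q=[F:N]$. The action of $g$ is determined by the coset $Ng$ and the tuple $(\kappa_N(x,xg))_{Nx\in F/N}$. This embeds $F/M(N)$ in $\Delta^q\rtimes(F/N)$, so $F/M(N)\in\CC$.

Let $\ell(g)=\sum_{Nx\in F/N}|\kappa_N(x,xg)|$. Since right multiplication permutes $F/N$, the cocycle relation gives $\ell(gg')\le\ell(g)+\ell(g')$. Suppose that $g$ is an element of the basis or the inverse of one. As $Nx$ varies, the edges $(x,xg)$ project to distinct unoriented edges of $N\backslash\T$, and at most four of those carry a non-trivial label. So $\ell(g)\le4$ in this case, and $\ell(g)\le4|g|$ in general.

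Let $\alpha>\varepsilon/4$, and choose $C$ such that every $r$-ball of $\Delta$ has at most $Ce^{\alpha r}$ elements. Choosing first the coset, then the lengths of the $q$ coordinates, then the coordinates, we see that the $r$-ball of $F/M(N)$ has at most
\[q\,(4r+1)^q\,C^q\,e^{4\alpha r}\]
elements. Hence $\omega(F/M(N))\le4\alpha$, and we let $\alpha$ decrease to $\varepsilon/4$.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{detect}
There is a non-empty subset $J\subseteq\{1,\ldots,4\}$ such that $\bigcup_{i\in J}[w_i]\in\A$.
\end{lemma}

\begin{proof}
As $\Delta$ is countable and non-amenable, it acts on a non-empty compact metrizable space $Z$ without invariant probability measure. We endow $\Prob(Z)$ with the weak-$*$ topology.

Choose a decreasing sequence $(F_j)_{j\ge1}$ of proper finite index normal subgroups of $F$ with trivial intersection. Since $F$ acts freely on edges, we may assume that $F_1$ is separating. Every normal subgroup of $F$ contained in $F_1$ is then separating. Let $P_j=[F_j,F_j]$, and let $N_{j,l}$ be the subgroup generated by $P_j$ and the $(l!)$-th powers of the elements of $F_j$. The $N_{j,l}$ are normal of finite index in $F$, and they decrease to $P_j$ as $l\to\infty$.

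The group $F/P_j$ is virtually $\mathbb{Z}^d$ for some $d\ge3$. So the walk on it is transient, and $\B^{P_j}$ is trivial by \eqref{fund}. Lemma \ref{escape} applies to $E$ and $(P_j)$. Let us compute $\kappa_{P_j}(1,G_k)$ along the trace. Almost surely, this sequence is eventually constant in $k$, and we call its final value $K_j\in\Delta$. Almost surely, for all large $j$, we also have $\kappa_{P_j}(1,G_k)=\kappa_{\{1\}}(1,G_k)$ for every $k$. Thus, almost surely,
\begin{equation}\label{stab}
K_j=K\text{ for all large }j,\qquad\text{where }K=\begin{cases}\delta_i&\text{if }\xi\in[w_i],\\1&\text{if }\xi\notin\bigcup_i[w_i].\end{cases}
\end{equation}

We claim that for every $j$, there is a deterministic $\eta_j\in\Prob(Z)$ such that the random measure $K_j\eta_j$ is $\A$-measurable. Fix $j$. For $N=N_{j,l}$, consider the continuous affine self-map of the compact convex set $\Prob(Z)^{F/N}$ that sends $\theta$ to
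\[Nx\longmapsto\sum_{g\in F}\mu(g)\,\kappa_N(x,xg)\,\theta(Nxg).\]
It has a fixed point $\theta_l$ by the Markov--Kakutani theorem. Set
\[\Theta_l(x)=\kappa_N(1,x)\,\theta_l(Nx).\]
By the cocycle relation, $\Theta_l(x)=\sum_g\mu(g)\Theta_l(xg)$. Moreover, $\Theta_l(x)$ depends only on the point $(1,N)\cdot x$. So $\Theta_l$ is invariant under $M(N)$, which belongs to $\mathcal{M}$ by Lemma \ref{small}.

After passing to a subsequence in $l$, we may assume that $\theta_l(N_{j,l}x)$ converges for every $x\in F$. The limit depends only on $P_jx$, and we denote it by $\theta(P_jx)$. For fixed $x$, we have $\kappa_{N_{j,l}}(1,x)=\kappa_{P_j}(1,x)$ for large $l$. Hence $\Theta_l$ converges pointwise to
\[\Theta(x)=\kappa_{P_j}(1,x)\,\theta(P_jx).\]
Apply Lemma \ref{closed}(1) to the functions $x\mapsto\int f\,d\Theta_l(x)$, for $f$ in a countable dense subset of $C(Z)$. We find that $\Theta(G_k)$ converges almost surely to an $\A$-measurable random measure $\Theta_\infty$. It follows that
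\[\theta(P_jG_k)=\kappa_{P_j}(1,G_k)^{-1}\,\Theta(G_k)\longrightarrow K_j^{-1}\Theta_\infty\]
almost surely. This limit is $\B^{P_j}$-measurable, so it is almost surely equal to a constant $\eta_j$. Thus $K_j\eta_j=\Theta_\infty$, which proves the claim.

Finally, let $\eta$ be the limit of a subsequence of $(\eta_j)$. By \eqref{stab}, $K_j\eta_j\to K\eta$ almost surely along this subsequence. So $K\eta$ is $\A$-measurable. The set $J=\{i\mid\delta_i\eta\ne\eta\}$ is non-empty because $\eta$ is not $\Delta$-invariant, and
\[\{K\eta\ne\eta\}=\Big\{\xi\in\bigcup_{i\in J}[w_i]\Big\}.\qedhere\]
\end{proof}

We have no control on $J$, but we can make up for this by taking the four words far apart.

\begin{proposition}\label{free}
The pair $(F,\mu)$ is divisible.
\end{proposition}

\begin{proof}
Let $w$ be a non-empty reduced word. Choose an element $t$ of the basis such that $w$ does not begin with $t^{\pm1}$. The sets $t^n[w]=[t^nw]$, for $n\in\mathbb{Z}$, are pairwise disjoint. Given $L\ge1$, apply Lemma \ref{detect} to the words $w_i=t^{iL}w$, and pick $i_0\in J$. Translating by $t^{-i_0L}$, we obtain $V_L\in\A$ such that
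\[[w]\subseteq V_L\subseteq[w]\cup\bigcup_{|n|\ge L}[t^nw].\]
Since $\sum_n\nu([t^nw])\le1$, we have $\nu(V_L\smallsetminus[w])\to0$ as $L\to\infty$. Hence $[w]\in\A$. As $w$ is arbitrary, $\A=\B$. This holds for every $\varepsilon>0$, and we conclude by Lemma \ref{closed}(2).
\end{proof}

\subsubsection{Reaching a prescribed entropy}\label{reaching}

We first extend divisibility to the class $\CC$.

\begin{lemma}\label{permanence}
Let $\mu$ be an admissible measure on $\Gamma$. Each of the following conditions implies that $(\Gamma,\mu)$ is divisible:
\begin{enumerate}
\item some finite index subgroup $\Gamma_0$, endowed with its hitting measure $\mu_0$, is divisible;
\item for every $\varepsilon>0$, there are $P_1,\ldots,P_s\trianglelefteq\Gamma$ such that each $(\Gamma/P_i,\mu)$ is divisible and $h(\Gamma/\bigcap_iP_i)\ge h(\Gamma)-\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
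(1) Let $X$ be a set of representatives of $\Gamma_0\backslash\Gamma$, and let $q=|X|$. For $x\in X$ and $g\in\Gamma$, write $xg=\sigma(x,g)x'$ with $\sigma(x,g)\in\Gamma_0$ and $x'\in X$. There is a constant $C$ such that $\sigma(x,g)$ has length at most $C|g|$ in $\Gamma_0$. For $M\trianglelefteq\Gamma_0$, let $M'\subseteq M$ be the kernel of the action of $\Gamma$ on $M\backslash\Gamma$. The cocycle $\sigma$ embeds $\Gamma/M'$ in $(\Gamma_0/M)^q\rtimes\Sym(X)$. Therefore
\[\omega(\Gamma/M')\le qC\,\omega(\Gamma_0/M),\]
and $\Gamma/M'\in\CC$ if $\Gamma_0/M\in\CC$.

Let $M_1,\ldots,M_r$ be given by the divisibility of $(\Gamma_0,\mu_0)$ for some $\varepsilon>0$, and let $K=\bigcap_iM_i'$. By \eqref{abramov},
\[h(\Gamma,\mu)-h(\Gamma/K,\mu)\le h(\Gamma_0,\mu_0)-h(\Gamma_0/K,\mu_0)\le\varepsilon,\]
where the last inequality holds because $K\subseteq\bigcap_iM_i$. Since $qC$ does not depend on $\varepsilon$, the pair $(\Gamma,\mu)$ is divisible.

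(2) Apply the divisibility of each $\Gamma/P_i$ with $\varepsilon/s$, and pull the resulting subgroups back to $\Gamma$. The corresponding quotients lie in $\CC$ and have growth rate at most $\varepsilon$. By Lemma \ref{submod}, the intersection $K$ of all these subgroups satisfies $h(\Gamma/K)\ge h(\Gamma/\bigcap_iP_i)-\varepsilon\ge h(\Gamma)-2\varepsilon$.
\end{proof}

\begin{corollary}\label{classC}
If $\Gamma\in\CC$ and $\mu$ is admissible, then $(\Gamma,\mu)$ is divisible.
\end{corollary}

\begin{proof}
Assume first that $\Gamma$ is free. The pair $(\Gamma_\mu,\mu)$ is divisible: either $\Gamma_\mu$ is cyclic and the entropy vanishes, or Proposition \ref{free} applies. By M.~Hall's theorem \cite{hall}, $\Gamma_\mu$ is a free factor, hence a retract, of a finite index subgroup $\Gamma_0$. The retraction fixes $\mu$, so it preserves the entropy. Thus $(\Gamma_0,\mu)$ is divisible by Lemma \ref{permanence}(2). The hitting measure on $\Gamma_0$ is $\mu$ itself, so $(\Gamma,\mu)$ is divisible by Lemma \ref{permanence}(1).

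In general, some finite index subgroup of $\Gamma$ has finitely many free quotients whose kernels intersect trivially. We apply Lemma \ref{permanence}(2) to this subgroup and its hitting measure, then Lemma \ref{permanence}(1).
\end{proof}

\begin{proposition}\label{full}
If $(\Gamma,\mu)$ is divisible, then $\mathcal{N}(\Gamma,\mu)=[0,h(\Gamma,\mu)]$.
\end{proposition}

\begin{proof}
The value $h(\Gamma)$ is attained by the trivial subgroup, so fix $\lambda\in[0,h(\Gamma))$. We construct normal subgroups $U_n,V_n$ of $\Gamma$, for $n\ge0$, such that:
\begin{enumerate}
\item[(a)] $h(\Gamma/U_n)\le\lambda<h(\Gamma/(U_n\cap V_n))$;
\item[(b)] $(\Gamma/V_n,\mu)$ is divisible, and $h(\Gamma/V_n)\le1/n$ if $n\ge1$;
\item[(c)] $U_n\cap V_n\subseteq U_{n+1}\cap V_{n+1}$ and $U_{n+1}\subseteq U_n$.
\end{enumerate}
We start with $U_0=\Gamma$ and $V_0=\{1\}$. Assume that $U_n$ and $V_n$ are constructed. By (a), (b) and \eqref{fund}, there are normal subgroups $M_1,\ldots,M_r$ containing $V_n$ such that $\Gamma/M_i\in\CC$ and $h(\Gamma/M_i)\le1/(n+1)$ for every $i$, and
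\[h(\Gamma/V_n)-h\Big(\Gamma/\bigcap_iM_i\Big)<h(\Gamma/(U_n\cap V_n))-\lambda.\]
Apply Lemma \ref{submod} to the pairs $U_n\subseteq U_n$ and $V_n\subseteq\bigcap_iM_i$. It gives
\[h\big(\Gamma/(U_n\cap M_1\cap\cdots\cap M_r)\big)>\lambda.\]
Let $i$ be the least index such that $h(\Gamma/(U_n\cap M_1\cap\cdots\cap M_i))>\lambda$. By (a), $i\ge1$. We set
\[U_{n+1}=U_n\cap M_1\cap\cdots\cap M_{i-1},\qquad V_{n+1}=M_i.\]
Then (a) holds by the choice of $i$, and (b) by Corollary \ref{classC}. Property (c) holds because $M_1,\ldots,M_r$ contain $V_n$.

Now let $N=\bigcap_nU_n$. By (c), we have $U_n\cap V_n\subseteq N\subseteq U_n$ for all $n$. So both $h(\Gamma/N)$ and $\lambda$ lie in the interval
\[\big[h(\Gamma/U_n),\ h(\Gamma/(U_n\cap V_n))\big].\]
By Lemma \ref{submod}, its length is at most $h(\Gamma/V_n)\le1/n$. Hence $h(\Gamma/N)=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vfree}]
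A finitely generated virtually free group belongs to $\CC$. The theorem thus follows from Corollary \ref{classC} and Proposition \ref{full}.
\end{proof}

\subsection{Proof of Theorem \ref{special}}

A second application of Lemma \ref{escape} shows that, when edge stabilizers are separable, virtually free quotients already see the whole boundary of the tree.

\begin{proposition}\label{separable}
Let $\Gamma\curvearrowright\T$ be an action as in Theorem \ref{special}(2), and let $\mu$ be admissible and generating. Then $(\Gamma,\mu)$ is divisible.
\end{proposition}

\begin{proof}
Let $\Gamma_j$ be the intersection of all subgroups of index at most $j$. It is normal of finite index. Let $P_j\trianglelefteq\Gamma$ be the subgroup generated by the elements of $\Gamma_j$ that fix a vertex. The sequence $(P_j)$ decreases. By separability, $\bigcap_jP_je\subseteq\bigcap_j\Gamma_je=\{e\}$ for every edge $e$.

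Since $P_j$ is generated by its vertex stabilizers, $\T_j=P_j\backslash\T$ is a tree \cite[Section I.5.4]{serre}. The group $\Gamma_j/P_j$ acts freely on it. Indeed, if $g\in\Gamma_j$, $p\in P_j$ and a vertex $x$ satisfy $g\cdot x=p\cdot x$, then $p^{-1}g\in P_j$ by definition. So $\Gamma/P_j$ is virtually free, and it acts on $\T_j$ with finite stabilizers.

Let us check transience. By ping-pong, $\Gamma$ contains a free group $L$ of rank two that acts freely on $\T$. Its minimal subtree $\T_L$ has a finite quotient under $L$. So $\T_L$ has finitely many $L$-orbits of pairs of distinct edges with a common source. For large $j$, no such pair is identified in $\T_j$. The map $\T_L\to\T_j$ is then a locally injective morphism between trees, hence injective, and therefore $L\cap P_j=\{1\}$. In particular, the walk on $\Gamma/P_j$ is transient. After discarding finitely many $P_j$, Lemma \ref{escape} applies to every finite set of edges.

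Fix a base vertex $v$ and an edge $e$. Let $\chi_j(g)\in\{0,1\}$ indicate whether the image of $e$ separates the images of $v$ and $g\cdot v$ in $\T_j$. This depends only on $P_jg$. It is also the parity of the number of crossings of $P_j\{e,\overline e\}$ by any edge path from $v$ to $g\cdot v$. Apply Lemma \ref{escape} to $E=\{e,\overline e\}$. Almost surely, $\chi_j(G_k)$ is eventually constant in $k$, and its limit is $\B^{P_j}$-measurable. Almost surely, for all large $j$, this limit is the indicator of the event that $e$ separates $v$ from the end $\lim_kG_k\cdot v$.

As $e$ varies, these events generate $\B$ by Theorem \ref{boundary}. Thus the $\B^{P_j}$ generate $\B$. Each $(\Gamma/P_j,\mu)$ is divisible by Corollary \ref{classC}, and we conclude by Lemmas \ref{closed}(2) and \ref{permanence}(2).
\end{proof}

It remains to find enough such actions for subgroups of right-angled Artin groups. The following lemma is close to the results of \cite{mo} on graph products. We give a direct proof of the form that we need.

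\begin{lemma}\label{raag}
Let $\Gamma$ be a finitely generated subgroup of a finitely generated right-angled Artin group $A$. Then $\Gamma$ has finitely many normal subgroups with trivial intersection, such that each of the corresponding quotients is virtually cyclic or has an action as in Theorem \ref{special}(2).
\end{lemma}

\begin{proof}
Let $x$ be a standard generator of $A$. Let $\rho_x:A\to A$ be the endomorphism that kills $x$ and fixes the other generators, and let $\phi_x:A\to\mathbb{Z}$ be the exponent sum of $x$. Then $A$ is an HNN-extension of $\rho_x(A)$ with stable letter $x$, over the subgroup $A_x$ generated by the neighbors of $x$ in the defining graph. Let $\T_x$ be its Bass-Serre tree.

The centralizer of $x$ is $C_A(x)=\langle x\rangle\times A_x$ \cite{servatius}. So the stabilizer of the edge $gA_x$ is $C_A(gxg^{-1})\cap\ker\phi_x$. The group $A$ is linear and residually finite \cite{hsuwise}, which has two consequences.
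\begin{itemize}
\item Centralizers and $\ker\phi_x$ are closed in the profinite topology. Hence edge stabilizers are separable in $A$, and their intersections with $\Gamma$ are separable in $\Gamma$.
\item Centralizers of subsets satisfy the descending chain condition. Hence, along any increasing sequence of non-empty sets of edges, the pointwise stabilizers in $\Gamma$ are eventually constant.
\end{itemize}

We now define $K_x\trianglelefteq\Gamma$, all of whose elements fix a vertex of $\T_x$. If $\Gamma$ fixes a vertex, let $K_x=\Gamma$. Otherwise, if $\Gamma$ fixes an end, let $K_x$ be the kernel of the Busemann morphism $\Gamma\to\mathbb{Z}$. Otherwise, if $\Gamma$ preserves a line, let $K_x$ be the kernel of the action on this line. In these three cases, $\Gamma/K_x$ is virtually cyclic.

In the remaining case, the action is of general type. Let $\T$ be its minimal subtree, and let $K_x$ be the kernel of the action on $\T$. The edge stabilizers of $\T$ contain $K_x$, so their images in $\Gamma/K_x$ are separable. By the chain condition, there is a finite subtree $Y\subseteq\T$ whose pointwise stabilizer is $K_x$. For the same reason, there is a segment $I\subseteq\T$ whose pointwise stabilizer $Q$ fixes every segment of $\T$ that contains $I$. Thus $Q$ fixes the whole half-tree of $\T$ beyond the last edge of $I$. Choose a hyperbolic element whose axis contains $I$. A suitable power $g$ of this element moves $Y$ into that half-tree, so $Q\subseteq gK_xg^{-1}=K_x$. Hence $I$ has trivial pointwise stabilizer in $\Gamma/K_x$, as required.

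Finally, let $g\in\bigcap_xK_x$. For each $x$, the element $g$ is conjugate in $A$ to some $y\in\rho_x(A)$. Then $\rho_x(g)$ is conjugate to $\rho_x(y)=y$, hence to $g$. Since endomorphisms preserve conjugacy, $g$ is conjugate to its image under the composition of all the $\rho_x$. This image is trivial, so $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
In case (2), the pair $(\Gamma,\mu)$ is divisible by Proposition \ref{separable}. In case (1), let $\Gamma_0$ be a finite index subgroup that embeds in a finitely generated right-angled Artin group. Its hitting measure $\mu_0$ is admissible and generating. Each quotient of $\Gamma_0$ given by Lemma \ref{raag} is divisible, either because its entropy vanishes or by Proposition \ref{separable}. So $(\Gamma_0,\mu_0)$ is divisible by Lemma \ref{permanence}(2), and $(\Gamma,\mu)$ is divisible by Lemma \ref{permanence}(1).

In both cases, the normal spectrum is full by Proposition \ref{full}. For $N\trianglelefteq\Gamma$, the Poisson boundary of $\Gamma/N$ is an ergodic stationary $\Gamma$-space of Furstenberg entropy $h(\Gamma/N,\mu)$. It is a quotient of the Poisson boundary of $\Gamma$, and it is the Poisson bundle over the Dirac mass at $N$. The last assertion of the theorem follows.
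\end{proof}

\end{document}
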